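# Mixing Times for the Hard-Sphere Metropolis Algorithm on the Torus at Low Density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Metropolis algorithm for $N$ hard spheres on a $d$-dimensional torus of side $L$, in which one sphere at a time attempts a displacement of size at most $h$. In dimension $d\ge2$, earlier convergence rates require either moves across the whole torus or a density that vanishes as $N$ grows. We show that, for every $h>0$ and every density below an explicit positive constant, the mixing time from the worst initial configuration is $L^{2+o(1)}$ sweeps. Following a strategy of Pillai and Smith for a constrained Ising process, we compare the chain with a non-local one where particles are sparse and treat the dense regions separately. At positive density this must be done on many length scales.

## 1. Introduction

The Metropolis algorithm was introduced in [16] to simulate hard discs in a periodic box. A disc is moved by a small random amount, and the move is undone if it creates an overlap. The rate of convergence of this chain at positive density is a long-standing question; see [5, 12, 14]. The chain has no useful monotonicity, it conserves the number of particles, and a disc inside a dense cluster may be unable to move until the rest of the cluster has dispersed. In this paper we determine the exponent of its mixing time at low positive density.

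Fix $d\ge2$ and a step size $h>0$. Let $\mathbb T=(\mathbb R/L\mathbb Z)^d$, and let
$$\Omega=\{x\in\mathbb T^N:\ |x_i-x_j|\ge1\text{ for all }i\ne j\}$$
be the set of configurations of $N$ labelled spheres of unit diameter. The process $\{X_t\}_{t\ge0}$ evolves as follows. At rate one, each particle $i$ proposes a uniform point $y\in x_i+[-h,h]^d$. It moves to $y$ if the resulting configuration lies in $\Omega$. A unit of time is thus one *sweep*, or $N$ proposals on average.

The process is reversible with respect to the uniform distribution $\pi$ on $\Omega$. Writing $P_t$ for its kernel, the mixing time is
$$\tau_{\rm mix}=\inf\Big\{t:\ \sup_{x\in\Omega}\|P_t(x,\cdot)-\pi\|_{\rm TV}\le\tfrac14\Big\}.$$

Our main result is the following.

**Theorem 1 (Mixing of the Hard-Sphere Metropolis Algorithm).** *Fix $d\ge2$, $h>0$ and*
$$0<\rho<\Big(\frac{\min(h,1)}4\Big)^d.$$
*There are constants $0<C_1,C_2,L_0<\infty$, depending only on $d,h,\rho$, such that for all $L\ge L_0$ and $1\le N\le\rho L^d$,*
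$$C_1L^2\le\tau_{\rm mix}\le L^2\exp\big(C_2(\log\log L)^2\big).$$

**Remark 1.1.** At fixed density, Theorem 1 says that $N^{1+2/d+o(1)}$ proposals are necessary and sufficient. For discs with $h\ge1$, it covers all area fractions below $\pi/64$. We have not optimized this constant, and we expect the true order of $\tau_{\rm mix}$ to be $L^2\log L$.

**Remark 1.2.** The bound on $\rho$ has to depend on $h$. There are disc packings of arbitrarily small density in which every disc is held in place by its neighbours [2, 13], including packings of tori [12]. Such a packing and its periodic repetitions are absorbing states when $h$ is small enough.

Our starting point is the analysis by Pillai and Smith [18] of a kinetically constrained Ising process on a torus with $n$ sites. They divide the state space according to density. On the sparse part, they use random paths to compare hard-core particles making local moves with hard-core particles that can jump anywhere, and so transfer a log-Sobolev inequality. They dispose of the dense part with a drift condition.

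Their comparison concerns $O(\log n)$ particles. The main difficulty at positive density is that dense regions can occur on every scale and can cut the torus into pieces. We therefore make the division separately for each path, and compare only two length scales at a time. The paths that meet a dense region are controlled by a quadratic-form version of a drift condition, Lemma 5.1. This costs the same diffusive factor as the unobstructed paths, so the exponent $2$ survives iteration over scales.

### 1.1. Related Work

The closest result for local moves is that of Diaconis, Lebeau and Michel [6]. For discs of radius $\epsilon$ in the unit square, they find the asymptotics of the spectral gap as $h\to0$, for fixed $N$ and $\epsilon$ with $N\epsilon$ small. This forces the density to be $O(1/N)$.

Kannan, Mahoney and Montenegro [14] prove rapid mixing for local moves in dimension one. In every dimension they prove it for *global* moves, whose proposals are uniform on the whole box, at volume fractions below $2^{-(d+1)}$. See [10] for a larger range of densities in the plane, and [11] for dynamics that insert and delete spheres. We know of no earlier polynomial mixing bound for local moves at fixed positive density in any dimension $d\ge2$.

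Diffusive bounds obtained by induction on scale are known for lattice gases with non-degenerate exchange rates [4, 15], and mobile clusters of vacancies were used for constrained lattice gases in [1]. The bounds of [18] were improved in [9]. Our use of the entropy inequality to control local densities goes back to the theory of hydrodynamic limits [8].

### 1.2. General Notation

Throughout, $d,h,\rho$ are fixed and $L$ is large. The letters $c,C$ denote positive constants that depend only on $d,h,\rho$ and may change between occurrences. We write $\#A$ for cardinality, $u_+=\max(u,0)$, and $\mathrm{Ent}(f^2)=\mathbb E[f^2\log(f^2/\mathbb Ef^2)]$. We also set
$$h'=\min(h,1),\qquad R=\frac{3}{2h'}.$$

## 2. A Roadmap for the Proof

Log-Sobolev inequalities require us to work first on a fine grid. Let $K$ be the power of two in $[L^{2d+5},2L^{2d+5})$, and set
$$\eta=L/K,\qquad \mathbb G=(\eta\mathbb Z/L\mathbb Z)^d,\qquad r=1-\sqrt d\,\eta .$$
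Let $\Omega_\eta$ be the set of $x\in\mathbb G^N$ with $|x_i-x_j|\ge r$ for all $i\neq j$, and let $\pi_\eta$ be its uniform distribution. Let $x^{i,y}$ denote $x$ with particle $i$ moved to $y$. The move $(i,y)$ is *legal* if $x^{i,y}\in\Omega_\eta$.

In the *discrete chain*, each particle proposes at rate one a uniform grid point within $\ell^\infty$-distance $h$, and moves if this is legal. Let $H$ be the number of such points. For $A\subset\mathbb G$, the part of the Dirichlet form coming from moves within $A$ is
$$\mathcal E_A(f)=\frac1{2H}\sum_i\sum_{y\in A}\mathbb E\Big[\mathbf 1\{x_i\in A,\ \|y-x_i\|_\infty\le h,\ (i,y)\text{ legal}\}\big(f(x^{i,y})-f(x)\big)^2\Big],$$
where $x\sim\pi_\eta$.

A *cube* is the set of grid points in a half-open axis-parallel cube with a corner in $\mathbb G$ and side $s=2^{-j}L\ge1$. This includes $\mathbb G$ itself. For a cube $Q$, let $Q^+$ be the set of points within distance $R$ of the corresponding closed cube. Since $r\ge1/2$, any box with sides at least $1$ contains at most $C$ particles per unit volume. We call this the *packing bound*.

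**Definition 2.1 (Dilute Cubes).** Let $\theta(s)=\rho+1/\log s$. A cube of side $s$ is *dilute* if it contains at most $\theta(s)s^d$ particles.

**Definition 2.2 (Cube Systems).** Condition $\pi_\eta$ on the set of labels in a cube $Q$ and on the positions of all particles outside $Q$. We call the resulting uniform distribution a *$Q$-system*. In its *global-move chain*, each particle in $Q$ proposes at rate one a uniform point of $Q$, and moves if this is legal.

Averaging the Dirichlet forms of these chains over the dilute $Q$-systems gives
$$\mathcal G_Q(f)=\frac1{2\,\#Q}\sum_i\sum_{y\in Q}\mathbb E\Big[\mathbf 1\{Q\text{ dilute},\ x_i\in Q,\ (i,y)\text{ legal}\}\big(f(x^{i,y})-f(x)\big)^2\Big].$$
When we work inside a fixed system, we keep the same notation and take expectations in that system.

We fix a large constant $s_0$, and then a sufficiently large constant $s_1\ge(2s_0)^{4/3}$. The upper bound in Theorem 1 is proved in five steps.

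- **Step 1.** In a dilute cube, the global-move chain satisfies a log-Sobolev inequality and particle counts are concentrated. See Lemma 3.1.
- **Step 2.** For cubes of side $s\in[s_0,s_1]$, we have $\mathcal G_Q\le C\mathcal E_{Q^+}$. See Lemma 4.1.
- **Step 3.** In a larger cube, the weight of the paths that meet a dense region is controlled by global moves in dilute subcubes of side $s'\approx s^{3/4}$. See Lemma 5.1.
- **Step 4.** Routing the remaining moves along paths gives $\mathcal G_Q\le(\log L)^C(s/s')^2\sum_W\mathcal G_W$, where $W$ ranges over these subcubes. See Lemma 6.1.
- **Step 5.** We iterate Step 4 a total of $O(\log\log L)$ times and then remove the grid. See Section 7.

## 3. Mixing at Low Density: The Global-Move Chain

Write $n_B$ for the number of particles in a set $B$. The main result of this section is:

**Lemma 3.1 (Global Moves in a Dilute Cube).** *Consider a dilute $Q$-system of side $s\ge s_0$ with $n$ particles. For every function $f$,*
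$$\mathrm{Var}(f)\le5\,\mathcal G_Q(f),\qquad \mathrm{Ent}(f^2)\le C\log L\;\mathcal G_Q(f).\tag{3.1}$$
*For every cube $B\subset Q$ and every $t\geq 0$,*
$$\Big|\mathbb En_B-n\frac{\#B}{\#Q}\Big|\le Cs^{d-1},\qquad \mathbb P\big(|n_B-\mathbb En_B|\ge t\big)\le2e^{-t^2/(10s^d)}.\tag{3.2}$$

We may assume $n\ge1$. Let $v$ be $\eta^d$ times the number of grid points at distance less than $r$ from a given grid point. As $L\to\infty$, it tends to the volume $v_d$ of the unit ball, and $4^{-d}v_d\le\pi/16<0.197$.

The *boundary layer* of $Q$ is the set of its points within distance $1$ of a face. Let $\beta$ be the fraction of $Q$ in this layer, so $\beta\le C/s$. For $s_0$ and $L$ large we have $\theta(s)<4^{-d}$, and so
$$\frac{nv}{s^d}\le\lambda:=0.197,\qquad \beta\le0.005.\tag{3.3}$$
Particles outside $Q$ exclude only points in the boundary layer. Hence each particle in $Q$ can legally move to at least a fraction $1-\lambda-\beta$ of $Q$.

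### 3.1. Coupling

We use the coupling of [14], and deduce concentration from contraction as in [17].

*Proof of (3.2) and the first inequality in (3.1).* Run the global-move chain in discrete time, choosing one uniform label at each step. Give two copies the same labels and proposals, and let $\Delta$ count the labels whose positions differ.

When a label with differing positions is chosen, the proposal is legal in both copies with probability at least $1-2\lambda-\beta$. When any other label is chosen, it is legal in exactly one copy with probability at most $2\Delta v/s^d$. Since $1-4\lambda-\beta>1/5$,
$$\mathbb E[\Delta_{k+1}\mid\text{past}]\le\Big(1-\frac1{5n}\Big)\Delta_k.\tag{3.4}$$
The chain is therefore irreducible, and its continuous-time version has spectral gap at least $1/5$ (see Theorem 13.1 of [20]).

Let $P$ be the one-step kernel. By (3.4), $P^kn_B$ is $(1-\frac1{5n})^k$-Lipschitz for the Hamming distance. Two possible successors of a state differ in at most two labels. So the increments of the Doob martingale of $n_B$ lie in intervals whose squared lengths sum to at most $20n$. Apply the Azuma–Hoeffding inequality and let the number of steps tend to infinity. As $n\le s^d$, this gives the tail bound in (3.2).

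Finally, let the second copy instead be the system of $n$ particles in $Q$ with periodic boundary conditions and no outside particles. The two acceptance rules differ only in the boundary layer, so (3.4) holds with an extra $\beta$ on the right. Starting both copies from their uniform distributions, we obtain $\limsup_k\mathbb E\Delta_k\le5n\beta\le Cs^{d-1}$. In the periodic system every particle is uniform on $Q$, which proves the estimate on the mean. ∎

### 3.2. The Log-Sobolev Inequality

For a generator $\mathcal L$, define
$$\Gamma(f,g)=\tfrac12\big(\mathcal L(fg)-f\mathcal Lg-g\mathcal Lf\big),\qquad \Gamma_2(f)=\tfrac12\mathcal L\Gamma(f,f)-\Gamma(f,\mathcal Lf).$$
We use the following result of Salez and Youssef [19].

**Theorem 2 (Curvature and Log-Sobolev Constants).** *Let $P$ be an irreducible reversible transition matrix on a finite set, with all non-zero entries at least $p\le1/2$, and let $\mathcal L=P-I$. Suppose that $\kappa>0$ and $\Gamma_2(f)\ge\kappa\Gamma(f,f)$ pointwise for all $f$. Then*
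$$\mathrm{Ent}(f^2)\le C_*\kappa^{-1}\log(1/p)\,\mathbb E[\Gamma(f,f)]$$
*for all $f$, where $C_*$ is a universal constant.*

The computation below separates commuting from non-commuting moves, as in the Bochner method of [3].

*Proof of the second inequality in (3.1).* Let $\mathcal L$ generate the global-move chain. Each legal move has rate $\omega=1/\#Q$; we include the trivial moves $(i,x_i)$. Let $q(x)$ be the total rate at $x$.

Fix $x$ and $f$. For a move $\mu$ legal at $x$ and a move $\nu$ legal at $\mu x$, put $D_\mu=f(\mu x)-f(x)$ and $D_{\nu\mu}=f(\nu\mu x)-f(x)$. Expanding the definition of $\Gamma_2$ gives
$$\Gamma_2(f)(x)=\frac{\omega^2}4\sum_{\mu,\nu}(D_{\nu\mu}-2D_\mu)^2-\frac\omega4\sum_\mu\big(q(x)+q(\mu x)\big)D_\mu^2+\frac12\Big(\omega\sum_\mu D_\mu\Big)^2.\tag{3.5}$$
Let $p_i$, $m_i$ and $S_i$ be the sums of $\omega$, $\omega D_\mu$ and $\omega D_\mu^2$ over the legal moves of particle $i$. Then $m_i^2\le p_iS_i$ and $\Gamma(f,f)(x)=\frac12\sum_iS_i$.

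Call two moves $\mu=(i,y)$ and $\nu=(j,z)$ that are legal at $x$ *compatible*, written $\mu\sim\nu$, if $i\ne j$ and $|y-z|\ge r$. Such moves can be performed in either order, with the same result. Let $c_\mu$ be the total rate of the moves compatible with $\mu$. We bound the three terms of (3.5) in turn.

1. Since $(u-2D_\mu)^2+(u-2D_\nu)^2\ge2(D_\mu-D_\nu)^2$ for every $u$, the compatible pairs contribute to the first term at least
$$\frac\omega2\sum_\mu c_\mu D_\mu^2-\frac{\omega^2}2\sum_{\mu\sim\nu}D_\mu D_\nu.$$
Pairs of moves of the same particle contribute $\sum_i(\frac54p_iS_i-m_i^2)$. We discard the remaining pairs.

2. Let $\mu=(i,y)$. A legal move at $x$ that is not compatible with $\mu$ either moves $i$ or has its target within $r$ of $y$. A legal move at $\mu x$ that is not compatible with $\mu$ either moves $i$ or has its target within $r$ of $x_i$. Thus $q(x)+q(\mu x)\le2(c_\mu+p_i+\lambda)$.

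3. Each move conflicts with moves of other particles of total rate at most $\lambda$. Hence the last term is at least
$$\frac{\omega^2}2\sum_{\mu\sim\nu}D_\mu D_\nu+\frac12\sum_im_i^2-\frac\lambda2\sum_iS_i.$$

Adding these bounds and using $p_i\ge1-\lambda-\beta\ge0.798$, we find
$$\Gamma_2(f)(x)\ge\sum_i\Big(\tfrac34p_iS_i-\tfrac12m_i^2-\lambda S_i\Big)\ge\sum_i\Big(\frac{p_i}4-\lambda\Big)S_i\ge\frac1{200}\Gamma(f,f)(x).$$
Now apply Theorem 2 to $I+\mathcal L/n$, with $\kappa=1/(200n)$ and $p=\omega/n$. Since $\log(n\,\#Q)\le C\log L$, the result follows. ∎

## 4. Mixing at Small Scales: Local Moves in a Bounded Cube

This is the only section that uses the relation between $\rho$ and $h$. Its main result is:

**Lemma 4.1 (Bounded Cubes).** *If $Q$ has side $s\in[s_0,s_1]$, then $\mathcal G_Q(f)\le C\,\mathcal E_{Q^+}(f)$ for all $f$.*

The key observation is that a particle on the boundary of a large empty ball can always step into that ball.

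**Lemma 4.2 (Entering an Empty Ball).** *Suppose that $p,q\in\mathbb R^d$ satisfy $|p|=R$, $|q|\ge R$ and $|p-q|\ge r$. Let $\epsilon_0=(h')^2/15$. Then for all $0.9h'\le t\le R$,*
$$|q-(1-t/R)p|\ge r+\epsilon_0.$$

*Proof.* Put $u=t/R$. Then
$$|q-(1-u)p|^2=(1-u)|q-p|^2+u|q|^2-u(1-u)R^2\ge(1-u)r^2+t^2\ge r^2+t(t-1/R).$$
Since $1/R=2h'/3$, the right side is at least $r^2+(h')^2/5\ge(r+\epsilon_0)^2$. ∎

*Proof of Lemma 4.1.* Condition on the labels in $Q^+$ and the positions of all other particles. Call the $n$ particles in $Q^+$ *mobile*, and set $k=\lfloor sh'/4\rfloor$. If $Q$ is dilute and $s_0$ is large, the packing bound and the assumption on $\rho$ give
$$n\le\theta(s)s^d+Cs^{d-1}<k^d.$$
Under the conditioning, $\mathcal G_Q(f)\le2n\mathrm{Var}(f)$, and $n$ is bounded. It therefore suffices to show that, whenever $1\le n<k^d$, the discrete chain restricted to moves within $Q^+$ has spectral gap at least $c$.

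In this proof we regard $Q$ as a closed cube in $\mathbb R^d$. Divide it into $k^d$ cubic *cells* of side $a=s/k$, so that $a/2\ge2/h'>R$. Assign each mobile particle to a cell containing its nearest point in $Q$. A cell is *tidy* if it is assigned no particle, or just one particle that sits at its centre.

We construct a bounded sequence of ideal moves, with targets in $\mathbb R^d$. Each will have length at most $0.9h'$. Each target will be at distance at least $r+\epsilon_0$ from all other particles and from the complement of $Q^+$ by at least $\epsilon_0$. To move a particle along a curve means to do so in steps of this length.

Suppose that some cell is untidy. Since $n<k^d$, some cell is empty. Choose an empty cell and an untidy cell as close as possible in the face-adjacency graph, and perform the following round.

1. The cells on a shortest path between them are tidy and occupied. Shift their particles from centre to centre, one at a time, until an empty cell $E$ is adjacent to the untidy cell $E'$. These moves keep distance at least $a/2\ge2$ from all other particles.

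2. Take a particle assigned to $E'$. Consider the polygonal curve from the centre of $E$ to the centre of $E'$, and on to the nearest point of $Q$ to this particle. Follow the curve to the first point $z$ that is within distance $R$ of a mobile particle $p$. Initially there is no such particle, so $|p-z|=R$. No particle is at distance less than $R$ from the curve up to $z$. The centres of cells other than $E,E'$ are at distance at least $a/2>R$ from the curve, so $p$ belongs to an untidy cell.

3. Move $p$ straight to $z$, with a first step of length $0.9h'$. Lemma 4.2 gives the required clearance. Then move it back along the curve to the centre of $E$, keeping distance at least $R\ge3/2$ from all other particles.

Each round reduces the number of particles in untidy cells, so all cells are tidy after at most $n$ rounds.

Any particle can now reach any empty centre by travelling along the faces of the cells, whose union is connected because $d\ge2$. Since there is always an empty centre, we can bring the $j$th mobile particle to the $j$th centre for every $j$. We finish with one move of length zero for each particle.

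Now replace each ideal target by an arbitrary grid point within distance $\epsilon_0/3$ of it. Every move remains legal, stays in $Q^+$ and has length at most $h$. The number of moves is bounded. So with probability at least $c$, the restricted chain makes exactly such a sequence of proposals in one unit of time. On this event, the final positions are independent and uniform among the grid points within $\epsilon_0/3$ of the designated centres.

This final distribution does not depend on the initial positions of the mobile particles. The chain thus satisfies Doeblin's condition at time one with constant $c$, and its spectral gap is at least $c$. ∎

## 5. Mixing at High Density: A Bound on Blocked Paths

Throughout this section, fix a dilute $Q$-system of side $s>s_1$. Let $s'$ be the number of the form $2^{-j}s$ in $(s^{3/4}/2,\,s^{3/4}]$, and put $\delta=1/(3\log s)$. Then
$$s'\ge s_0,\qquad \theta(s')\ge\theta(s)+\delta.$$
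Let $m$ be the least power of two exceeding $C_0/\delta$, where $C_0\ge4$ is a large constant depending only on $d$. Put $M=ms/s'$.

Divide $Q$ into $M^d$ *blocks* of side $s'/m$. A *window* is a cube of side $s'$ that is a union of blocks. The windows are indexed by $\{0,\dots,M-m\}^d$, and neighbouring windows differ by a shift of one block. For each $y\in Q$, fix a window $W(y)$ containing $y$.

For windows $W,W'$, let $\gamma(W,W')$ be the path of neighbouring windows from $W$ to $W'$ that corrects the coordinates in order. We use two standard facts:
$$\text{each path has at most }dM\text{ windows, and each window lies on at most }dM^{d+1}\text{ paths.}\tag{5.1}$$

**Definition 5.1 (Blocked Paths).** A window is *heavy* if it contains more than $\theta(s')(s')^d-1$ particles. A path is *blocked* if it contains a heavy window. Define
$$\Phi(x)=\frac1{\#Q}\sum_{i:\,x_i\in Q}\#\big\{y\in Q:\ \gamma(W(x_i),W(y))\text{ or }\gamma(W(y),W(x_i))\text{ is blocked in }x\big\}.$$

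The main result of this section is:

**Lemma 5.1 (Weight of Blocked Paths).** *For every function $g$ on the $Q$-system,*
$$\mathbb E[\Phi g^2]\le(\log L)^C\Big(\frac s{s'}\Big)^2\sum_W\mathcal G_W(g)+\frac1{20}\mathbb E[g^2],$$
*where the sum is over all windows.*

We have no information about the dynamics inside a heavy window. However, the density must rise on the way to it, and this rise takes place in dilute windows, where Lemma 3.1 applies.

To measure the rise, define the density of a block or window to be its number of particles per unit volume. Let $\mathrm{osc}(W)$ be the largest difference between the densities of two blocks of $W$. Set
$$\tau=\frac\delta{16dM},\qquad \Psi_W=\mathbf 1\{W\text{ dilute}\}\,\big(\mathrm{osc}(W)-\tau\big)_+^2.$$

**Lemma 5.2 (Blocking Forces a Gradient).** *In every configuration of the $Q$-system,*
$$\Phi\le(\log s)^CM^2(s')^d\sum_W\Psi_W.$$

*Proof.* Call a window *low* if its density is at most $\theta(s)+\delta/4$. Low windows are not heavy when $s_1$ is large. The $(M/m)^d$ windows that tile $Q$ have average density at most $\theta(s)$. By Markov's inequality, at least $(\delta/4)(M/m)^d$ of them are low.

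Suppose that $\gamma(W,W')$ is blocked, and let $W_0$ be any low window. Follow $\gamma(W_0,W)$ and then $\gamma(W,W')$ up to the first heavy window. This gives windows $W_0,\dots,W_k$ with $1\le k\le2dM$, of which $W_0,\dots,W_{k-1}$ are dilute.

By the packing bound, the density of $W_{k-1}$ is at least $\theta(s')-C/m$, where this $C$ depends only on $d$. For $C_0$ large, this is at least $\theta(s)+3\delta/4$. Consecutive windows share a block, so their densities differ by at most the sum of their oscillations. Therefore
$$2\sum_{j<k}\mathrm{osc}(W_j)\ge\frac\delta2,\qquad\text{and so}\qquad\sum_{j<k}\big(\mathrm{osc}(W_j)-\tau\big)_+\ge\frac\delta8.$$
By the Cauchy–Schwarz inequality,
$$1\le\frac{128dM}{\delta^2}\Big(\sum_{V\in\gamma(W_0,W)}\Psi_V+\sum_{V\in\gamma(W,W')}\Psi_V\Big).$$

Average this over the low windows $W_0$, and sum over all blocked paths $\gamma(W,W')$. By (5.1), the number of blocked paths is at most
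$$C\delta^{-3}m^dM^{d+2}\sum_V\Psi_V.$$
Each window contains at most $C(s')^d$ particles and a fraction $(m/M)^d$ of $Q$. So each blocked path contributes at most $C(s')^d(m/M)^d$ to $\Phi$. Since $m$ and $\delta^{-1}$ are at most $C\log s$, the lemma follows. ∎

**Lemma 5.3 (Gradients Are Unlikely).** *Let $\sigma=(s')^d/(320m^{2d})$. In every dilute $W$-system,*
$$\log\mathbb E\,e^{\sigma\Psi_W}\le e^{-\sqrt s}.$$

*Proof.* Since $M\le2ms^{1/4}$, we have $\tau\ge s^{-1/4}(\log s)^{-C}$. By (3.2), the mean densities of the blocks of $W$ are within $Cm^d/s'$ of a common value. This is at most $\tau/4$ when $s_1$ is large.

If $\mathrm{osc}(W)>\tau+t$, the density of some block must then differ from its mean by at least $(\tau+t)/4$. By the tail bound in (3.2),
$$\mathbb P\big(\mathrm{osc}(W)>\tau+t\big)\le2m^de^{-2\sigma(\tau+t)^2}\le2m^de^{-2\sigma\tau^2}e^{-2\sigma t^2}.$$
It follows that
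$$\mathbb Ee^{\sigma\Psi_W}-1=\int_0^\infty2\sigma te^{\sigma t^2}\,\mathbb P\big(\mathrm{osc}(W)>\tau+t\big)\,dt\le2m^de^{-2\sigma\tau^2}.$$
Finally, $\sigma\tau^2\ge s^{3d/4-1/2}(\log s)^{-C}\ge s(\log s)^{-C}$, because $d\ge2$. ∎

*Proof of Lemma 5.1.* In a dilute $W$-system, the variational formula for entropy gives
$$\sigma\,\mathbb E[\Psi_Wg^2]\le\mathrm{Ent}(g^2)+\mathbb E[g^2]\log\mathbb Ee^{\sigma\Psi_W}.$$
Bound the two terms by (3.1) and Lemma 5.3. Then average over the $W$-systems within the $Q$-system, recalling that $\Psi_W=0$ when $W$ is not dilute. This gives
$$\sigma\,\mathbb E[\Psi_Wg^2]\le C\log L\;\mathcal G_W(g)+e^{-\sqrt s}\,\mathbb E[g^2].$$
There are at most $M^d$ windows, so Lemma 5.2 yields
$$\mathbb E[\Phi g^2]\le(\log L)^CM^2\sum_W\mathcal G_W(g)+(\log s)^CM^{d+2}e^{-\sqrt s}\,\mathbb E[g^2].$$
The last coefficient is at most $1/20$ when $s_1$ is large, and $M\le C(s/s')\log L$. ∎

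## 6. Mixing at Moderate Density: Comparison Across Scales

We keep the notation of Section 5. The main result of this section is:

**Lemma 6.1 (Comparison of Two Scales).** *If $Q$ has side $s>s_1$, then for all $f$,*
$$\mathcal G_Q(f)\le(\log L)^C\Big(\frac s{s'}\Big)^2\sum_W\mathcal G_W(f).$$

*Proof.* It suffices to prove this in each dilute $Q$-system and then average. Consider a legal move of particle $i$ from $p$ to $y$, and let $\xi$ be the configuration of the other particles. Call the move *open* if $\gamma(W(p),W(y))$ is not blocked in $\xi$. Write $\mathcal G_Q=\mathcal G^{\rm open}+\mathcal G^{\rm rest}$ accordingly.

*Open moves.* We route these through random intermediate points, as in [18]. Fix $i$ and $\xi$. Let $F\subset Q$ be the set of legal positions of particle $i$, and let $\varphi(y)$ be the value of $f$ when it is at $y\in F$. For a window $W$, set
$$S_W=\sum_{y,y'\in F\cap W}\big(\varphi(y)-\varphi(y')\big)^2.$$

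Let $W_0,\dots,W_k$ be a path that is not blocked in $\xi$. Applying (3.3) in $W_j$, we see that $F\cap W_{j-1}\cap W_j$ occupies at least a fraction
$$1-\frac1m-\lambda-\beta\ge\frac12$$
of $W_j$. Choose $y_j$ uniformly from this set, independently for $1\le j\le k$. For $y_0\in F\cap W_0$ and $y_{k+1}\in F\cap W_k$,
$$\big(\varphi(y_0)-\varphi(y_{k+1})\big)^2\le(k+1)\sum_{j=0}^k\big(\varphi(y_j)-\varphi(y_{j+1})\big)^2.$$
Average over the intermediate points and sum over the endpoints. The $j$th summand then contributes at most $4S_{W_j}$.

Now sum over all unblocked paths. By (5.1) and the identity $\#Q=(M/m)^d\,\#W$,
$$\frac1{\#Q}\sum_{(p,y)\text{ open}}\big(\varphi(p)-\varphi(y)\big)^2\le4d^2m^dM^2\sum_{W\text{ not heavy in }\xi}\frac{S_W}{\#W}.$$
A window that is not heavy in $\xi$ is still dilute after particle $i$ is added. All configurations have the same probability, so summing over $i$ and $\xi$ gives
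$$\mathcal G^{\rm open}(f)\le4d^2m^dM^2\sum_W\mathcal G_W(f).\tag{6.1}$$

*The remaining moves.* Let $g=f-\mathbb Ef$. A path that is blocked in $\xi$ is blocked both before and after the move. Using $(g(x')-g(x))^2\le2g(x')^2+2g(x)^2$ and reversibility, we get
$$\mathcal G^{\rm rest}(f)\le2\,\mathbb E[\Phi g^2].$$
By Lemma 5.1 and the Poincaré inequality in (3.1),
$$\mathcal G^{\rm rest}(f)\le(\log L)^C\Big(\frac s{s'}\Big)^2\sum_W\mathcal G_W(f)+\frac12\mathcal G_Q(f).\tag{6.2}$$
Add (6.1) and (6.2), and absorb the last term into the left side. ∎

## 7. Proof of Theorem 1

We first bound the mixing time of the discrete chain $\{Y_t\}_{t\ge0}$.

**Proposition 7.1.** *There is a time $t_*\le L^2\exp(C(\log\log L)^2)$ such that, from every initial state, the law of $Y_{t_*}$ is within $1/L$ of $\pi_\eta$ in total variation.*

*Proof.* For $s\ge s_0$, let $A(s)$ be the least constant such that $\mathcal G_Q\le A(s)\mathcal E_{Q^+}$ for all cubes $Q$ of side $s$. Lemma 4.1 gives $A(s)\le C$ for $s\le s_1$.

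For $s>s_1$, every window satisfies $W^+\subset Q^+$, and each point lies in at most $Cm^d$ of the sets $W^+$. Thus $\sum_W\mathcal E_{W^+}\le Cm^d\mathcal E_{Q^+}$, and Lemma 6.1 gives
$$\frac{A(s)}{s^2}\le(\log L)^C\frac{A(s')}{(s')^2}.$$
Starting from $s=L$, we reach the interval $[s_0,s_1]$ after $O(\log\log L)$ steps. Hence $A(L)\le L^2\exp(C(\log\log L)^2)$.

The cube $\mathbb G$ is always dilute, since $N\le\rho L^d$. By (3.1),
$$\mathrm{Ent}(f^2)\le A_*\,\mathcal E_{\mathbb G}(f),\qquad A_*=C\log L\;A(L).$$
By the standard entropy bound for finite chains [7, Section 3], the total variation distance $D(t)$ from $\pi_\eta$ then satisfies
$$2D(t)^2\le\log(\#\Omega_\eta)\,e^{-2t/A_*}.$$
Since $\log\#\Omega_\eta\le dN\log K$, we may take $t_*=CA_*\log L$. ∎

*Proof of the upper bound.* For $p\in\mathbb T$, let $[p]$ be the grid point with $p\in[p]+[0,\eta)^d$. Fix $x\in\Omega$. By the choice of $r$, we have $[x]\in\Omega_\eta$. Start $X$ at $x$ and $Y$ at $[x]$.

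Attach to each proposal of $Y$ an independent uniform offset in $[0,\eta)^d$. Define $X'_t$ by placing each particle at its position in $Y_t$ plus the offset of its last accepted proposal. A particle with no accepted proposal stays at its position in $x$.

Run $X$ and $X'$ with the same clocks. While they agree, their next proposals can be coupled to coincide except with probability $C\eta$. A common proposal receives the same decision unless its distance to some other particle lies in $[1-2\sqrt d\eta,1)$. This has probability at most $CN\eta$. Since $t_*\le L^3$,
$$\mathbb P(X_{t_*}\ne X'_{t_*})\le CN^2t_*\eta\le C/L.\tag{7.1}$$

Let $\widetilde\pi$ be the law of a sample from $\pi_\eta$ with independent uniform offsets added. Given the accepted proposals of $Y$, their offsets are independent and uniform. A particle with no accepted proposal is still at its initial grid point, and each particle is uniform on $\mathbb G$ under $\pi_\eta$. So by Proposition 7.1, the probability that such a particle exists at time $t_*$ is at most $1/L+N/K^d$. Therefore
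$$\|\mathrm{Law}(X'_{t_*})-\widetilde\pi\|_{\rm TV}\le C/L.\tag{7.2}$$

Finally, $\widetilde\pi$ is uniform on the set $\widetilde\Omega=\{x:[x]\in\Omega_\eta\}$, which contains $\Omega$. In each configuration of $\widetilde\Omega\setminus\Omega$, some pair of particles is at a distance in $[1-2\sqrt d\eta,1)$. Under $\widetilde\pi$, each particle is uniform, given the others, on a set of volume at least $L^d/2$. Hence
$$\|\widetilde\pi-\pi\|_{\rm TV}=\widetilde\pi(\widetilde\Omega\setminus\Omega)\le CN^2\eta\le C/L.\tag{7.3}$$
Together, (7.1), (7.2) and (7.3) show that $\tau_{\rm mix}\le t_*$ for large $L$. ∎

*Proof of the lower bound.* Let $u(x)$ be the first coordinate of particle $1$, and let $f(x)=\sqrt2\cos(2\pi u(x)/L)$. This particle is uniform under $\pi$, so $f$ has mean $0$ and variance $1$. Its Dirichlet form is at most $4\pi^2h^2/L^2$. By the spectral theorem and Jensen's inequality,
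$$\mathbb E_\pi[f\,P_tf]\ge e^{-4\pi^2h^2t/L^2}.$$
For $t>\tau_{\rm mix}$ we have $\|P_tf\|_\infty\le2\sqrt2\cdot\frac14$, so the left side is at most $1/\sqrt2$. It follows that
$$\tau_{\rm mix}\ge\frac{\log2}{8\pi^2h^2}\,L^2.\qquad∎$$

## References

[1] L. Bertini and C. Toninelli. Exclusion processes with degenerate rates: convergence to equilibrium and tagged particle. *J. Stat. Phys.* 117, 2004.

[2] K. Böröczky. Über stabile Kreis- und Kugelsysteme. *Ann. Univ. Sci. Budapest. Eötvös Sect. Math.* 7, 1964.

[3] A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. *J. Funct. Anal.* 232, 2006.

[4] N. Cancrini, F. Martinelli and C. Roberto. The logarithmic Sobolev constant of Kawasaki dynamics under a mixing condition revisited. *Ann. Inst. H. Poincaré Probab. Statist.* 38, 2002.

[5] P. Diaconis. The Markov chain Monte Carlo revolution. *Bull. Amer. Math. Soc.* 46, 2009.

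[6] P. Diaconis, G. Lebeau and L. Michel. Geometric analysis for the Metropolis algorithm on Lipschitz domains. *Invent. Math.* 185, 2011.

[7] P. Diaconis and L. Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. *Ann. Appl. Probab.* 6, 1996.

[8] M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. *Comm. Math. Phys.* 118, 1988.

[9] I. Hartarsky, F. Martinelli and C. Toninelli. Coalescing and branching simple symmetric exclusion process. *Ann. Appl. Probab.* 32, 2022.

[10] T. Hayes and C. Moore. Lower bounds on the critical density in the hard disk model via optimized metrics. arXiv:1407.1930, 2014.

[11] T. Helmuth, W. Perkins and S. Petti. Correlation decay for hard spheres via Markov chains. *Ann. Appl. Probab.* 32, 2022.

[12] P. Höllmer, N. Noirault, B. Li, A. C. Maggs and W. Krauth. Sparse hard-disk packings and local Markov chains. *J. Stat. Phys.* 187, 2022.

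[13] M. Kahle. Sparse locally-jammed disk packings. *Ann. Comb.* 16, 2012.

[14] R. Kannan, M. Mahoney and R. Montenegro. Rapid mixing of several Markov chains for a hard-core model. *Proceedings of ISAAC*, 2003.

[15] S. L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. *Comm. Math. Phys.* 156, 1993.

[16] N. Metropolis, A. Rosenbluth, M. Rosenbluth, A. Teller and E. Teller. Equation of state calculations by fast computing machines. *J. Chem. Phys.* 21, 1953.

[17] Y. Ollivier. Ricci curvature of Markov chains on metric spaces. *J. Funct. Anal.* 256, 2009.

[18] N. Pillai and A. Smith. Mixing times for a constrained Ising process on the two-dimensional torus at low density. *Ann. Inst. H. Poincaré Probab. Statist.* 55, 2019.

[19] J. Salez and P. Youssef. Intrinsic regularity in the discrete log-Sobolev inequalities. arXiv:2503.02793, 2025.

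[20] D. Levin, Y. Peres and E. Wilmer. *Markov Chains and Mixing Times.* American Mathematical Society, 2009.
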